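\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ss}{\mathcal S}
\newcommand{\G}{\Gamma}
\newcommand{\ov}{\overline}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\str}{\operatorname{str}}

\begin{document}

\title[Simplicial volume of convex projective manifolds]{Barycenters and the simplicial volume of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed convex real projective manifold has positive simplicial volume if and only if its universal cover is indecomposable. This answers a question of Bucher, Francaviglia and Rago. The proof shows that the Hilbert volume of a projective simplex is exponentially concentrated around one point, which plays the role of the barycenter of a tuple of vertices in a tree. The same estimate characterizes, for every $k$, the Hilbert geometries whose $k$-simplices have uniformly bounded volume. As applications we establish Savage's bound on the volume of simplices of positive definite matrices, and we show that above a splitting rank all real cohomology classes of a convex cocompact projective group are bounded.
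\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The simplicial volume $\|M\|$ of a closed oriented manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles \cite{Gromov}. Bounding it from below amounts to exhibiting a bounded cocycle, and this is usually difficult. The model argument is the one given by Gromov and Thurston for hyperbolic manifolds \cite{Gromov,Thurston}: every singular simplex may be replaced by the convex hull of its vertices, and the volumes of these hulls are uniformly bounded.

The first half of this argument makes sense in every convex real projective manifold. The second half is in doubt, because the universal cover may contain flats, and simplices in a flat can be arbitrarily large. We show that in top dimension it holds nevertheless, with one obvious exception.

\medskip
A \emph{properly convex domain} is the projectivization $\Omega=\PP(C)$ of a non-empty open convex cone $C\subseteq V=\RR^{d+1}$ whose closure contains no line. Both $C$ and $\Omega$ are called \emph{decomposable} if $C=C_1+C_2$, where $V=V_1\oplus V_2$ is a non-trivial splitting and $C_i$ is such a cone in $V_i$. A \emph{convex projective manifold} is a quotient $M=\Omega/\G$, where $\G$ is a discrete torsion-free subgroup of the group $\Aut(\Omega)$ of projective automorphisms of $\Omega$.

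A \emph{section} of $\Omega$ is a non-empty intersection of $\Omega$ with a projective subspace. A \emph{$k$-simplex} of $\Omega$ is a subset of $\Omega$ obtained by projectivizing the set of strictly positive combinations of $k+1$ linearly independent vectors of $\ov C$. In particular its vertices may be ideal. We write $\Vol$ for the Hilbert volume (see \S~\ref{sec:cones}), and $v_k(\Omega)\in(0,\infty]$ for the supremum of the $k$-dimensional Hilbert volumes of the $k$-simplices of $\Omega$.

Our main theorem reads as follows.

\begin{thmi}\label{thm:main}
Let $M=\Omega/\G$ be a closed oriented convex projective manifold of dimension $d\geq 1$. The following conditions are equivalent:
\begin{enumerate}
\item $\Omega$ is indecomposable;
\item $v_d(\Omega)<\infty$;
\item $\|M\|>0$;
\item no finite cover of $M$ admits a non-trivial smooth circle action.
\end{enumerate}
When they hold, we have
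$$
\|M\|\geq \frac{\Vol(M)}{v_d(\Omega)}\ .
$$
\end{thmi}

Whether (1) implies (3) is Question~1.4 of Bucher, Francaviglia and Rago \cite{BFR}. As they explain, a positive answer was known in the following cases, by unrelated methods.
\begin{itemize}
\item The domain $\Omega$ is symmetric \cite{LS,Bucher}.
\item The group $\G$ is hyperbolic \cite{Mineyev}, which happens exactly when $\Omega$ is strictly convex \cite{BenoistI}. More generally, $\G$ is hyperbolic relative to proper subgroups \cite{MY,Franceschini}, as in the examples of \cite{BenoistIV,BV}.
\item The Euler characteristic of $M$ is non-zero. This follows from the inequality $|\chi(M)|\leq \frac{d+2}{4}\|M\|$ proved in \cite{BFR}.
\end{itemize}
These cases include the examples that we know of, but it is unknown whether they exhaust all possibilities. In particular it is unknown whether $\G$ must be relatively hyperbolic when $\Omega$ is indecomposable and not symmetric. Our proof needs no structure theory for $\G$ and treats all cases at once. We are not aware of an earlier proof of the volume bound (2), even for the non-strictly convex examples of \cite{BenoistIV,BV}.

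Theorem~\ref{thm:main} is a projective counterpart of Gromov's conjecture that closed non-positively curved manifolds of negative Ricci curvature have positive simplicial volume (see \cite{CW}). We make no claim about that conjecture.

\medskip
Our strategy resembles the barycenter construction of Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti \cite[\S~4]{BBFIPP}. For a group acting on a tree, they build cocycles as sums, over all vertices $w$, of an alternating function of the projections of a tuple to the neighbourhood of $w$. Such a sum is bounded because only one vertex, the barycenter of the tuple, can contribute. The signed volume of a projective simplex has the same shape:
$$
\int_\Omega \varepsilon_w\big(r_w(x_0),\ldots,r_w(x_d)\big)\, d\!\Vol(w)\ .
$$
Here $r_w(x)$ is the direction of $x$ as seen from $w$. The alternating function $\varepsilon_w$, familiar from \cite{Sullivan}, equals $\pm1$ when the directions positively span $T_w\Omega$ and $0$ otherwise.

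Many points contribute to this integral. We prove that a simplex still has a barycenter, in the sense that its volume density decays exponentially away from one point (Theorem~\ref{thm:barycenter}). The reason is the one that makes barycenters in trees unique. Two distant points of large density would be joined by a path with a long stretch along which the vertices fall into two clusters, one ahead and one behind. In a tree such a stretch contributes nothing. In a convex domain it can keep contributing only if the domain degenerates to a decomposable one.

No group is involved in this argument, and it applies to simplices of any dimension. Let us call \emph{$k$-dimensional limit} of $\Omega$ any properly convex domain of $\PP(\RR^{k+1})$ which is a limit of domains projectively equivalent to $k$-dimensional sections of $\Omega$.

\begin{thmi}\label{thm:volume}
Let $\Omega$ be a properly convex domain of dimension $d$, and let $1\leq k\leq d$. Then $v_k(\Omega)<\infty$ if and only if no $k$-dimensional limit of $\Omega$ is decomposable.
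\end{thmi}

The decomposable planar domains are the triangles. For $k=2$, both conditions in Theorem~\ref{thm:volume} are known to be equivalent to the Gromov hyperbolicity of the Hilbert metric, by Colbois, Vernicos and Verovic \cite{CVV} and by Benoist \cite{BenoistH} respectively. For $k\geq 3$ the theorem also covers domains that contain flats.

\subsection*{Applications}
The volume estimate has some further consequences, of which we record three.

\subsubsection*{Positive Definite Matrices}
The symmetric space $\operatorname{SL}_n(\RR)/\operatorname{SO}(n)$ is the projectivization of the cone of positive definite symmetric matrices. Savage \cite{Savage} stated that its top-dimensional projective simplices have uniformly bounded volume. Bucher \cite{Bucher} showed that his argument is incorrect and treated the case $n=3$, while Lafont and Schmidt \cite{LS} obtained positivity of the simplicial volume for larger $n$ with a different family of simplices. Savage's statement is true for every $n$.

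\begin{cori}\label{cor:savage}
If $\Omega$ is an indecomposable homogeneous properly convex domain of dimension $d$, then $v_d(\Omega)<\infty$. In particular, for every $n\geq 2$ the top-dimensional projective simplices of $\operatorname{SL}_n(\RR)/\operatorname{SO}(n)$ have uniformly bounded Riemannian volume.
\end{cori}

\begin{proof}
By Lemma~\ref{lem:closed} every $d$-dimensional limit of $\Omega$ is equivalent to $\Omega$, so Theorem~\ref{thm:volume} applies. The extreme rays of a closed decomposable cone lie in $\PP(V_1)\sqcup\PP(V_2)$ and meet both pieces. Those of the positive semidefinite cone are spanned by the matrices of rank one and form a connected set, so this cone is indecomposable. By homogeneity, the Hilbert and Riemannian volumes are proportional.
\end{proof}

\subsubsection*{Bounded Classes in Lower Degrees}
For a non-empty subset $X\subseteq\Omega$, let $s(X)$ be the largest dimension of a decomposable section of $\Omega$ that meets $X$. Borrowing a term used by Lafont and Wang for symmetric spaces \cite{LW}, we call $s(X)$ the \emph{splitting rank}. The next result concerns the groups called naively convex cocompact in \cite{DGK}.

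\begin{thmi}\label{thm:rank}
Let $\G<\Aut(\Omega)$ be a discrete group that preserves a non-empty closed convex subset $X\subseteq \Omega$ and acts cocompactly on it. Then the comparison map
$$
{\rm H}^k_{\rm b}(\G,\RR)\longrightarrow {\rm H}^k(\G,\RR)
$$
is surjective for every $k>s(X)$.
\end{thmi}

If $\Omega$ is strictly convex then $s(X)=1$, and we obtain surjectivity in all degrees $k\geq2$, as in Mineyev's theorem on hyperbolic groups \cite{Mineyev}.

\subsubsection*{Mapping Degrees and Minimal Volume}
The simplicial volume satisfies $|\deg f|\cdot\|M\|\leq\|M'\|$ for every map $f\colon M'\to M$, and it bounds the minimal volume from below up to a dimensional constant \cite[\S\S~0.2 and 0.5]{Gromov}. Theorem~\ref{thm:main} therefore gives the following.

\begin{cori}\label{cor:degree}
Let $M=\Omega/\G$ be a closed oriented convex projective $d$-manifold with $\Omega$ indecomposable. Then $M$ has positive minimal volume, and every continuous map $f\colon M'\to M$ from a closed oriented $d$-manifold satisfies
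$$
|\deg f|\leq v_d(\Omega)\,\frac{\|M'\|}{\Vol(M)}\ .
$$
\end{cori}

\section{Norms and limits of convex cones}\label{sec:cones}

From now on a \emph{cone} is a non-empty open convex subset $C$ of a finite-dimensional real vector space $V$ which is stable under positive homotheties and whose closure contains no line. We often use the inclusion $C+\ov C\subseteq C$. If $\Omega=\PP(C)$, every element of $\Aut(\Omega)$ has a unique linear lift of determinant $\pm1$ preserving $C$, and we identify it with this lift.

Our first tool is the order-unit norm (see e.g.~\cite{LN}). For $x\in C$ the set
$$
B_x=\{v\in V\ |\ x+v\in\ov C,\ x-v\in\ov C\}
$$
is a symmetric convex body. We denote by $\|\cdot\|_x$, or by $\|\cdot\|^C_x$, the norm with unit ball $B_x$. For $t>0$ we thus have $\|v\|_x\leq t$ if and only if $tx\pm v\in \ov C$. It follows that
\begin{equation}\label{eq:monotone}
\|x\|_x=1\, ,\qquad B_{\lambda x}=\lambda B_x\ \text{ for }\lambda>0\, ,\qquad B_x\subseteq B_y\ \text{ if } y-x\in\ov C\ .
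\end{equation}
If $h\colon W\to V$ is an injective linear map and $h(y)\in C$, then $h^{-1}C$ is a cone with closure $h^{-1}\ov C$, and
\begin{equation}\label{eq:natural}
\|v\|_y^{h^{-1}C}=\|h(v)\|^C_{h(y)}\qquad\text{for every } v\in W\ .
\end{equation}

The differential at $x$ of the projection $C\to\Omega$ identifies $T_{[x]}\Omega$ with $V/\RR x$. The \emph{Hilbert metric}, normalized as one half of the logarithm of the cross-ratio, is the Finsler metric whose unit ball at $[x]$ is the image of $B_x$. The reader may take this as its definition. The \emph{Hilbert volume} is the measure whose density assigns to this ball the volume $\omega_d$ of the Euclidean unit ball of $\RR^d$, where $d=\dim\Omega$. Both are $\Aut(\Omega)$-invariant. By \eqref{eq:natural}, the Hilbert metric of $\Omega$ restricts on each section to the Hilbert metric of that section. The volume of a $k$-simplex is measured in the $k$-dimensional section containing it.

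\medskip
Our second tool is compactness. Let $\mathbb B$ be the closed unit ball of the Euclidean norm $|\cdot|$ on $\RR^N$. A sequence of cones $C_n\subseteq\RR^N$ \emph{converges} to a cone $C$ if $\ov C_n\cap\mathbb B\to\ov C\cap\mathbb B$ in the Hausdorff metric. By convexity, this is equivalent to the following two conditions:
\begin{itemize}
\item[(a)] every point of $C$ belongs to $C_n$ for all large $n$;
\item[(b)] every accumulation point of a sequence $v_n\in\ov C_n$ belongs to $\ov C$.
\end{itemize}
Again by convexity, (a) implies that every compact subset of $C$ lies in $C_n$ for all large $n$. A \emph{pointed cone} is a pair $(C,x)$ with $x\in C$. Pointed cones in $\RR^N$ form a metrizable space on which $\GL_N(\RR)$ acts by homeomorphisms.

The next two lemmas are forms of the compactness theorem of Benz\'ecri \cite{Benzecri}. We include their short proofs.

\begin{lemma}\label{lem:compact}
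Let $(C_n,x_n)$ be a sequence of pointed cones in $\RR^N$.
\begin{enumerate}
\item If it converges to $(C,x)$, then $\|\cdot\|^{C_n}_{x_n}\to\|\cdot\|^C_x$ uniformly on compact sets.
\item If there is $\Lambda\geq1$ such that $\Lambda^{-1}|v|\leq\|v\|^{C_n}_{x_n}\leq\Lambda|v|$ for all $n$ and $v$, then a subsequence converges to a pointed cone.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $t>\|v\|_x$ then $tx\pm v\in C$, so $tx_n\pm v\in C_n$ for large $n$, and $\limsup\|v\|_{x_n}\leq t$. If $t>\liminf\|v\|_{x_n}$ then $tx_n\pm v\in\ov C_n$ along a subsequence, so $\|v\|_x\leq t$ by (b). This gives pointwise convergence, which for norms on $\RR^N$ is uniform on compact sets.

(2) Since $\|x_n\|_{x_n}=1$, the sequence $x_n$ is bounded. By the Blaschke selection theorem we may assume that $x_n\to x$ and that $\ov C_n\cap\mathbb B\to K\cap\mathbb B$, where $K$ is a closed convex set stable under positive homotheties. Since $x_n+\Lambda^{-1}\mathbb B\subseteq\ov C_n$, the point $x$ is interior to $K$. It remains to see that $K$ contains no line. If $\pm v\in K$ and $\epsilon>0$, then the points $\epsilon x\pm v$ are interior to $K$, so $\epsilon x_n\pm v\in C_n$ for large $n$. Hence $|v|\leq\Lambda\epsilon$, and $v=0$.
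\end{proof}

Let $\Omega=\PP(C)$ have dimension $d$, let $X\subseteq\Omega$, and let $1\leq k\leq d$. We denote by $\Ss_k(\Omega,X)$ the set of pointed cones $(h^{-1}C,y)$ in $\RR^{k+1}$, where $h\colon\RR^{k+1}\to V$ is an injective linear map with $h(y)\in C$ and $[h(y)]\in X$. This set and its closure are $\GL_{k+1}(\RR)$-invariant. The $k$-dimensional limits of $\Omega$ are, by definition, the domains $\PP(D)$ such that $(D,y)$ lies in the closure of $\Ss_k(\Omega,\Omega)$ for some $y$.

\begin{lemma}\label{lem:closed}
Suppose that $X=G\cdot X_0$ for a subgroup $G<\Aut(\Omega)$ and a compact set $X_0\subseteq\Omega$. Then $\Ss_k(\Omega,X)$ is closed.
\end{lemma}

\begin{proof}
Let $(h_n^{-1}C,y_n)\in\Ss_k(\Omega,X)$ converge to $(D,y)$. Composing $h_n$ with an element of $G$ and a positive homothety does not change $h_n^{-1}C$. After passing to a subsequence we may thus assume that $h_n(y_n)\to x\in C$, with $[x]\in X_0$. By \eqref{eq:natural} and Lemma~\ref{lem:compact}(1), the maps $h_n$ are isometric embeddings for norms that converge to $\|\cdot\|_y^D$ and to $\|\cdot\|_x^C$. A subsequence therefore converges to an injective linear map $h$ with $h(y)=x$. Conditions (a) and (b) show that $h_n^{-1}C\to h^{-1}C$, so $D=h^{-1}C$.
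\end{proof}

Finally, we need an elementary fact about convex bodies.

\begin{lemma}\label{lem:bodies}
Let $P\subseteq P'$ be symmetric convex bodies in $\RR^m$ with $P'\not\subseteq 2P$. Then $\Leb(P')\geq(1+3^{-m})\Leb(P)$.
\end{lemma}

\begin{proof}
Take $p\in P'\setminus 2P$ and a linear form $\ell$ such that $|\ell|\leq1$ on $P$ and $\ell(p)>2$. The set $\frac23p+\frac13P$ is contained in $P'$. It is disjoint from $P$, because $\ell>1$ on it.
\end{proof}

\section{Barycenters of simplices: Proof of Theorem~\ref{thm:volume}}\label{sec:barycenter}

Fix $N\geq2$. We say that a set $\Ff$ of pointed cones in $\RR^N$ is \emph{unsplit} if it is closed and $\GL_N(\RR)$-invariant, and contains no pair $(C,x)$ with $C$ decomposable.

Let $e_1,\ldots,e_N$ be the standard basis of $\RR^N$, and let $S=(0,\infty)^N$. The logarithmic coordinates
$$
u_i=\log(x_i/x_N)\, ,\qquad i=1,\ldots,N-1\, ,
$$
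identify the simplex $\PP(S)$ with $\RR^{N-1}$. For $x,y\in S$ we set
$$
\rho(x,y)=\max_{i,j}\ \log\frac{x_iy_j}{x_jy_i}\ .
$$
This is a distance on $\PP(S)$ which dominates the $\ell^\infty$-distance in the coordinates $u$. If $C$ is a cone containing $S$, we denote by $f_C$ the density of the Hilbert volume of $\PP(C)$ with respect to the measure $du$ on $\PP(S)$.

The following statement takes the place of the uniqueness of barycenters in trees.

\begin{thm}\label{thm:barycenter}
For every unsplit set $\Ff$ there is a constant $A>0$ with the following property. Let $C\supseteq S$ be a cone such that $(C,x)\in\Ff$ for every $x\in S$. Then there is a point $\bar x\in S$ such that
$$
f_C(x)\leq N!\,\exp\Big(1-\frac{\rho(x,\bar x)}{A}\Big)\qquad\text{for every }x\in S\ .
$$
In particular, the Hilbert volume of $\PP(S)$ in $\PP(C)$ is at most
$$
e\,N!\,(N-1)!\,(2A)^{N-1}\ .
$$
\end{thm}

We call $\bar x$ a \emph{barycenter} of the simplex. To find it, we first examine what happens along a line that separates the vertices into two clusters.

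Let $\RR^N=E\oplus F$ with $E,F\neq0$, and let $C$ be a cone. Suppose that $a\in E\cap\ov C$ and $b\in F\cap\ov C$ satisfy $a+b\in C$. Then the points
$$
x_t=e^ta+b\, ,\qquad t\in\RR\, ,
$$
belong to $C$, and we abbreviate $\|\cdot\|_{x_t}$ to $\|\cdot\|_t$. For $s\leq t$, both $x_t-x_s$ and $e^{-s}x_s-e^{-t}x_t$ lie in $\ov C$. Hence, by \eqref{eq:monotone}, for every vector $z$,
\begin{equation}\label{eq:twosided}
t\mapsto\|z\|_t\ \text{ is non-increasing,}\qquad t\mapsto e^t\|z\|_t\ \text{ is non-decreasing.}
\end{equation}
If $C$ were the sum of a cone in $E$ and a cone in $F$, the first function would be constant for $z\in F$ and the second for $z\in E$. The next lemma shows that in an unsplit set this cannot hold for long, even approximately.

\begin{lemma}\label{lem:strip}
For every unsplit set $\Ff$ there is $L>0$ with the following property. If $C,E,F,a,b$ are as above and $(C,x_t)\in\Ff$ for every $t\in\RR$, then at least one of the following holds:
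\begin{enumerate}
\item there is $v\in E$ with $e^L\|v\|_L>2\|v\|_0$;
\item there is $w\in F$ with $\|w\|_L<\frac12\|w\|_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Then for every integer $n\geq3$ there are $C_n,E_n,F_n,a_n,b_n$ for which both alternatives fail with $L=n$. By \eqref{eq:twosided}, the corresponding norms satisfy
\begin{equation}\label{eq:strip}
e^t\|v\|_t\leq2\|v\|_0\, ,\qquad \|w\|_t\geq\tfrac12\|w\|_0
\end{equation}
for all $v\in E_n$, $w\in F_n$ and $0\leq t\leq n$. We shall produce a decomposable member of $\Ff$ by passing to the limit twice.

\smallskip
\emph{Step 1: the two summands are uniformly transverse.} Let $z=v+w$ with $v\in E_n$ and $w\in F_n$. Taking $t=\log 8<3$ in \eqref{eq:strip}, we get
$$
\|z\|_0\geq\|z\|_t\geq\tfrac12\|w\|_0-\tfrac14\|v\|_0\geq\tfrac14\|w\|_0-\tfrac14\|z\|_0\ .
$$
Hence $\|w\|_0\leq5\|z\|_0$ and $\|v\|_0\leq6\|z\|_0$, so that
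\begin{equation}\label{eq:transverse}
\|z\|_0\leq\|v\|_0+\|w\|_0\leq 11\|z\|_0\ .
\end{equation}

\smallskip
\emph{Step 2: the first limit.} We may assume that $\dim E_n$ is constant. We apply John's theorem to the restrictions of $\|\cdot\|_0$ to $E_n$ and $F_n$, and use the $\GL_N(\RR)$-invariance of $\Ff$. This allows us to assume that $E_n=E$ and $F_n=F$ are fixed complementary coordinate subspaces, on each of which $\|\cdot\|_0$ is within a factor $\sqrt N$ of the Euclidean norm. By \eqref{eq:transverse}, the norms $\|\cdot\|_0$ are then uniformly equivalent to the Euclidean norm on all of $\RR^N$.

By Lemma~\ref{lem:compact}(2), a subsequence of $(C_n,a_n+b_n)$ converges to a pointed cone $(C,a+b)$, where $a=\lim a_n\in E\cap\ov C$ and $b=\lim b_n\in F\cap\ov C$. From now on $x_t$ and $\|\cdot\|_t$ refer to these limit data. Since $\Ff$ is closed, we have $(C,x_t)\in\Ff$ for every $t$. By Lemma~\ref{lem:compact}(1), the inequalities \eqref{eq:strip} hold for all $v\in E$, $w\in F$ and \emph{all} $t\geq0$.

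\smallskip
\emph{Step 3: a decomposable cone.} Let $\pi_E$ and $\pi_F$ be the projections associated to $E\oplus F$. Let $C_E$ be the interior of $E\cap\ov C$ in $E$, and let $C_F=\pi_F(C)$. We claim that these are cones in $E$ and in $F$, containing $a$ and $b$ respectively.

If $v\in E$ and $\|v\|_0\leq\frac12$, then $x_t\pm e^tv\in\ov C$ for every $t\geq0$, by \eqref{eq:strip}. Dividing by $e^t$ and letting $t\to\infty$ we obtain $a\pm v\in\ov C$. Thus $a\in C_E$. The closure of $C_E$ is $E\cap\ov C$, which contains no line, so $C_E$ is a cone.

The set $C_F$ is open in $F$, convex and stable under positive homotheties, and it contains $b$. Suppose that $\pm w\in\ov{C_F}$, and let $\epsilon>0$. Then $\epsilon b\pm w\in C_F$, so there are $v_\pm\in E$ with $v_\pm+\epsilon b\pm w\in C$. Since $a\in C_E$, we have $\epsilon e^ta-v_\pm\in\ov C$ for large $t$. Adding these two relations gives $\epsilon x_t\pm w\in C$, whence $\|w\|_t\leq\epsilon$. Now \eqref{eq:strip} gives $\|w\|_0\leq2\epsilon$. Therefore $w=0$, and $C_F$ is a cone.

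It follows that $C'=C_E+C_F$ is a decomposable cone containing $x_0=a+b$.

\smallskip
\emph{Step 4: the second limit.} Set $g_t=e^t\pi_E+\pi_F$. We check that $g_t^{-1}C\to C'$ as $t\to+\infty$; degenerations of this kind go back to \cite{Benzecri}.

If $v\in C_E$ and $w=\pi_F(c)$ with $c\in C$, then for large $t$
$$
g_t(v+w)=c+\big(e^tv-\pi_E(c)\big)\in C+\ov C\subseteq C\ .
$$
This is condition (a). For (b), let $t_n\to+\infty$, and suppose that the vectors $v_n+w_n\in g_{t_n}^{-1}\ov C$ converge to $v+w$, with $v_n\in E$ and $w_n\in F$. Then $e^{t_n}v_n+w_n\in\ov C$, so $w_n\in\ov{C_F}$ and $v_n+e^{-t_n}w_n\in\ov C$. In the limit, $w\in\ov{C_F}$ and $v\in E\cap\ov C$, that is, $v+w\in\ov{C'}$.

The pointed cones $(g_t^{-1}C,x_0)=g_t^{-1}\cdot(C,x_t)$ belong to $\Ff$. Their limit $(C',x_0)$ therefore belongs to $\Ff$ as well, which is a contradiction.
\end{proof}

We now measure how thin the simplex is at each of its points. Let $C\supseteq S$ be a cone. For $x\in S$, the box $Q_x=\prod_i[-x_i,x_i]$ is contained in $B_x$, because $\ov S\subseteq\ov C$. We set
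$$
\theta(x)=\min\{T\geq 1\ |\ B_x\subseteq T\,Q_x\}\ .
$$
The function $\theta$ is invariant under positive homotheties, and it is continuous by Lemma~\ref{lem:compact}(1). We write $x\wedge y$ for the coordinatewise minimum of $x$ and $y$.

\begin{lemma}\label{lem:theta}
For all $x,y\in S$ we have
\begin{enumerate}
\item $f_C(x)\leq N!/\theta(x)$;
\item $\theta(x\wedge y)\leq\max\{\theta(x),\theta(y)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B'$ be the image of $B_x$ under the map $v\mapsto(v_i/x_i)_i$. The body $B'$ contains $[-1,1]^N$. It also contains a vector $p$ with $|p_i|=\theta(x)$ for some $i$. Hence it contains the convex hull of $\pm p$ and of the vectors $\pm e_j$, $j\neq i$, and so
$$
\Leb(B')\geq 2^N\theta(x)/N!\ .
$$
In the coordinates $u$, the unit ball of the Hilbert metric at $[x]$ is the image $B''$ of $B'$ under $q\mapsto(q_i-q_N)_{i<N}$. Since $\|x\|_x=1$, on each fibre of $B'\to B''$ the coordinate $q_N$ ranges over an interval of length at most $2$. By Fubini's theorem, $\Leb(B')\leq2\Leb(B'')$. Since $\omega_{N-1}\leq2^{N-1}$, we conclude that
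$$
f_C(x)=\frac{\omega_{N-1}}{\Leb(B'')}\leq\frac{N!}{\theta(x)}\ .
$$

(2) Let $z=x\wedge y$ and $T=\max\{\theta(x),\theta(y)\}$. Both $x-z$ and $y-z$ lie in $\ov S\subseteq\ov C$. By \eqref{eq:monotone},
$$
B_z\subseteq B_x\cap B_y\subseteq TQ_x\cap TQ_y=TQ_z\ . \qedhere
$$
\end{proof}

Part (2) says that, in logarithmic coordinates, the sublevel sets of $\theta$ are tropically convex in the sense of \cite{DS}. Tropical segments will be our substitute for the geodesics of a tree.

\begin{prop}\label{prop:twopoints}
Let $\Ff$ and $C$ be as in Theorem~\ref{thm:barycenter}. Let $L$ be given by Lemma~\ref{lem:strip}, and set $A=2N^23^NL$. If $x,y\in S$ satisfy $\theta(x)\leq T$ and $\theta(y)\leq T$, then
$$
\rho(x,y)\leq A\,(1+\log T)\ .
$$
\end{prop}

\begin{proof}
Set $r_i=\log(x_i/y_i)$, so that $\rho(x,y)=\max_i r_i-\min_i r_i$. We may assume that this number is positive. Cutting at the largest gap between consecutive values of the $r_i$, we obtain a partition $\{1,\ldots,N\}=I\sqcup J$ into non-empty sets such that
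$$
t_0=\max_{j\in J}r_j\, ,\qquad t_1=\min_{i\in I}r_i\qquad\text{satisfy}\qquad t_1-t_0\geq\frac{\rho(x,y)}{N-1}\ .
$$
Let $E$ be the span of the $e_i$, $i\in I$, and let $F$ be the span of the $e_j$, $j\in J$. Put
$$
a=\sum_{i\in I}y_ie_i\, ,\qquad b=\sum_{j\in J}x_je_j\, ,\qquad z_t=e^ta+b\ .
$$
The points $z_t$ lie in $S$, so $(C,z_t)\in\Ff$ for every $t\in\RR$. For $t\in[t_0,t_1]$ we have $z_t=x\wedge e^ty$, and therefore $\theta(z_t)\leq T$ by Lemma~\ref{lem:theta}(2).

Consider the symmetric convex bodies
$$
P_t=E\cap e^{-t}B_{z_t}\subseteq E\, ,\qquad R_t=F\cap B_{z_t}\subseteq F\ .
$$
They are the unit balls of the norms $e^t\|\cdot\|_{z_t}$ on $E$ and $\|\cdot\|_{z_t}$ on $F$. By \eqref{eq:twosided}, $P_t$ decreases and $R_t$ increases with $t$. Lemma~\ref{lem:strip}, applied with $e^ta$ in place of $a$, shows that for every $t$
$$
P_t\not\subseteq2P_{t+L}\qquad\text{or}\qquad R_{t+L}\not\subseteq2R_t\ .
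$$
By Lemma~\ref{lem:bodies}, the function $\psi(t)=\Leb_F(R_t)/\Leb_E(P_t)$ thus satisfies
\begin{equation}\label{eq:growth}
\psi(t+L)\geq(1+3^{-N})\,\psi(t)\qquad\text{for every } t\in\RR\ .
\end{equation}

On the other hand, for $t\in[t_0,t_1]$ we have $Q_{z_t}\subseteq B_{z_t}\subseteq TQ_{z_t}$. The boxes $Q'=\prod_{i\in I}[-y_i,y_i]$ and $Q''=\prod_{j\in J}[-x_j,x_j]$ do not depend on $t$, and
$$
Q'\subseteq P_t\subseteq TQ'\, ,\qquad Q''\subseteq R_t\subseteq TQ''\ .
$$
Hence any two values of $\psi$ on $[t_0,t_1]$ differ by a factor at most $T^N$.

Let $m$ be the integer part of $(t_1-t_0)/L$. Comparing with \eqref{eq:growth} we get $(1+3^{-N})^m\leq T^N$. Since $\log(1+3^{-N})\geq\frac12 3^{-N}$, this gives $m\leq2N3^N\log T$. Finally,
$$
\rho(x,y)\leq(N-1)(m+1)L\leq A\,(1+\log T)\ . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barycenter}]
By Proposition~\ref{prop:twopoints}, the sublevel sets of the continuous function $\theta$ on $\PP(S)\cong\RR^{N-1}$ are bounded. Hence $\theta$ attains its minimum at some point $\bar x$. For $x\in S$, the same proposition with $T=\theta(x)$ gives
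$$
\theta(x)\geq\exp\Big(\frac{\rho(x,\bar x)}{A}-1\Big)\ .
$$
The estimate on $f_C$ now follows from Lemma~\ref{lem:theta}(1). The estimate on the volume follows by integration, since
$$
\int_{\RR^{N-1}}e^{-|u|_\infty/A}\,du=(N-1)!\,(2A)^{N-1}\ . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Write $\Omega=\PP(C)$ and set $N=k+1$. Suppose first that no $k$-dimensional limit of $\Omega$ is decomposable. Then the closure $\Ff$ of $\Ss_k(\Omega,\Omega)$ is unsplit. Every $k$-simplex of $\Omega$ has the form $\PP(h(S))$, where $h\colon\RR^N\to V$ is injective and $S\subseteq h^{-1}C$. Theorem~\ref{thm:barycenter}, applied to the cone $h^{-1}C$, bounds its volume by a constant that depends only on $\Ff$.

Conversely, suppose that cones $D_n=h_n^{-1}C$ converge to a decomposable cone $D=D'+D''$. After a linear change of coordinates, the standard basis consists of some vectors of $D'$ followed by some vectors of $D''$. Then $S\subseteq D$. Multiplying the first group of coordinates by $e^t$ preserves both $D$ and $S$, and it acts on $\PP(S)\cong\RR^{N-1}$ as a non-trivial one-parameter group of translations. The positive continuous function $f_D$ is invariant under these translations, so $\PP(S)$ has infinite volume in $\PP(D)$.

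The simplex $\PP(S)$ is an increasing union of simplices with compact closure in $\PP(D)$. Given $R>0$, we may therefore choose such a simplex $\Delta$ of volume greater than $R$. For large $n$ we have $\ov\Delta\subseteq\PP(D_n)$. By Lemma~\ref{lem:compact}(1), the volume densities of $\PP(D_n)$ converge on $\Delta$ to that of $\PP(D)$. By Fatou's lemma, $\Delta$ has volume greater than $R$ in $\PP(D_n)$ for large $n$. Its image under $h_n$ is a $k$-simplex of $\Omega$ of the same volume, so $v_k(\Omega)=\infty$.
\end{proof}

\section{Simplicial volume: Proof of Theorem~\ref{thm:main}}\label{sec:simplicial}

Let $M=\Omega/\G$ be closed and oriented, with $\Omega=\PP(C)$ of dimension $d$. We prove the implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)$.

\medskip
$(1)\Rightarrow(2)$. By Lemma~\ref{lem:closed} the set $\Ss_d(\Omega,\Omega)$ is closed. Every $d$-dimensional limit of $\Omega$ is therefore projectively equivalent to $\Omega$, and is indecomposable. Theorem~\ref{thm:volume} gives $v_d(\Omega)<\infty$.

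\medskip
$(2)\Rightarrow(3)$. We use the straightening argument of Gromov and Thurston, with the projective simplices also used in \cite{Savage,Bucher,BFR}. Fix a Lebesgue measure on $V$. For $p\in\Omega$, let $\hat p\in C$ be the unique lift of $p$ such that $\Leb(B_{\hat p})=1$. The map $p\mapsto\hat p$ is continuous and $\G$-equivariant. If $\sigma\colon\Delta^k\to\Omega$ is a singular simplex with vertices $p_0,\ldots,p_k$, we define the smooth simplex
$$
\str(\sigma)(t_0,\ldots,t_k)=\big[\,t_0\hat p_0+\cdots+t_k\hat p_k\,\big]\ .
$$
Linear interpolation in $C$ between $\widehat{\sigma(t)}$ and $\sum_i t_i\hat p_i$ gives a homotopy from $\sigma$ to $\str(\sigma)$ which is equivariant and compatible with faces. Hence $\str$ descends to a chain map on the singular chains of $M$ which is chain homotopic to the identity.

Let $\nu$ be the continuous $d$-form defined by the Hilbert volume and the orientation, and let $k=d$. If the vectors $\hat p_i$ are linearly dependent, then $\str(\sigma)$ takes values in a section of dimension less than $d$, and it pulls $\nu$ back to zero. Otherwise $\str(\sigma)$ is an embedding onto the closure of a $d$-simplex of $\Omega$. In both cases
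$$
\Big|\int_{\str(\sigma)}\nu\,\Big|\leq v_d(\Omega)\ .
$$

Let now $\sum_j a_j\sigma_j$ be a real fundamental cycle of $M$. Then $\sum_j a_j\str(\sigma_j)$ is a smooth fundamental cycle. Integration over it agrees with integration over $M$ on smooth $d$-forms, and by uniform approximation also on continuous ones. Therefore
$$
\Vol(M)=\sum_j a_j\int_{\str(\sigma_j)}\nu\ \leq\ v_d(\Omega)\sum_j|a_j|\ .
$$
Taking the infimum over all fundamental cycles gives $\|M\|\geq\Vol(M)/v_d(\Omega)>0$.

\medskip
$(3)\Rightarrow(4)$. The simplicial volume is multiplicative under finite covers \cite{Gromov}. By a theorem of Yano \cite{Yano}, it vanishes for every closed connected oriented smooth manifold with a non-trivial smooth circle action.

\medskip
$(4)\Rightarrow(1)$. This implication is classical, and we recall the argument. Suppose that $C=C_1+C_2$ with respect to $V=V_1\oplus V_2$, and let $\pi$ be the projection onto $V_1$ along $V_2$. Every extreme ray of $\ov C$ lies in $V_1$ or in $V_2$, so it consists of eigenvectors of $\pi$. Since $\G$ permutes the extreme rays, the same is true for each conjugate $\gamma\pi\gamma^{-1}$, $\gamma\in\G$. The extreme rays span $V$, so all these conjugates are diagonal in one basis, with entries $0$ and $1$. There are thus finitely many of them, and a finite index subgroup $\G'<\G$ commutes with $\pi$.

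The maps $e^t\pi+(\operatorname{Id}-\pi)$ define a one-parameter subgroup of $\Aut(\Omega)$ that commutes with $\G'$. It descends to a flow on $M'=\Omega/\G'$, whose generating vector field has no zeros. The domain $\Omega$ carries a smooth $\Aut(\Omega)$-invariant Riemannian metric, namely the one induced by the Hessian of the logarithm of the characteristic function of $C$ \cite{Vinberg}. Our flow is isometric for this metric. Its closure in the compact Lie group $\operatorname{Isom}(M')$ is a torus of positive dimension, and this torus contains a circle. So (4) fails, and the proof of Theorem~\ref{thm:main} is complete.

\section{Bounded classes above the splitting rank}\label{sec:rank}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Write $\Omega=\PP(C)$, let $d=\dim\Omega$, and fix $o\in C$ with $[o]\in X$. For $\gamma_0,\ldots,\gamma_k\in\G$ consider the smooth simplex
$$
\sigma(\gamma_0,\ldots,\gamma_k)\colon\Delta^k\to\Omega\, ,\qquad t\mapsto\big[\,t_0\gamma_0o+\cdots+t_k\gamma_ko\,\big]\ .
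$$
It takes values in $X$, because $X$ is convex and $\G$-invariant. To a smooth $k$-form $\alpha$ on $\Omega$ we associate the homogeneous cochain
$$
c_\alpha(\gamma_0,\ldots,\gamma_k)=\int_{\sigma(\gamma_0,\ldots,\gamma_k)}\alpha\ .
$$
By Stokes' theorem, $\alpha\mapsto c_\alpha$ is a $\G$-equivariant chain map that extends the identity of $\RR$.

The discrete group $\G$ acts properly on the contractible manifold $\Omega$. Using a partition of unity, one sees that each space of forms is a direct summand of a coinduced $\G$-module. The de Rham complex of $\Omega$ is thus a resolution of $\RR$ by acyclic $\G$-modules. It follows that every class in ${\rm H}^k(\G,\RR)$ is represented by $c_\alpha$ for some closed $\G$-invariant $k$-form $\alpha$ (compare \cite{Dupont}). In particular we may assume that $s(X)<k\leq d$, and it suffices to show that $c_\alpha$ is bounded.

Since $X/\G$ is compact, there is a constant $\kappa$ with the following property: on every $k$-plane tangent to $\Omega$ at a point of $X$, the density $|\alpha|$ is at most $\kappa$ times the $k$-dimensional Hilbert volume density. By Lemma~\ref{lem:closed}, the set $\Ff=\Ss_k(\Omega,X)$ is closed. Each of its cones is linearly isomorphic to the cone over a $k$-dimensional section meeting $X$. Since $k>s(X)$, the set $\Ff$ is unsplit.

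If the vectors $\gamma_io$ are linearly dependent, then $c_\alpha(\gamma_0,\ldots,\gamma_k)=0$. Otherwise, let $h\colon\RR^{k+1}\to V$ send the standard basis to these vectors. Then $(h^{-1}C,x)\in\Ff$ for every $x\in S$, and Theorem~\ref{thm:barycenter} gives
$$
|c_\alpha(\gamma_0,\ldots,\gamma_k)|\leq\kappa\,e\,(k+1)!\,k!\,(2A)^k\ ,
$$
where $A$ depends only on $\Ff$.
\end{proof}

\begin{rem}\label{rem:sharp}
We close with three examples that mark the limits of our statements.

Without a cocompact group of automorphisms, indecomposability does not bound the volume of simplices. A square is indecomposable, but its dilations about a vertex converge to a triangle. By Theorem~\ref{thm:volume} it contains triangles of arbitrarily large area.

The constant $v_d(\Omega)$ in Theorem~\ref{thm:main} cannot be replaced by one that depends only on $d$. Indeed, the Hilbert area is unbounded on the space of convex projective structures on a fixed closed surface of genus at least two \cite{AC}, while the simplicial volume does not change.

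Finally, the condition $k>s(X)$ in Theorem~\ref{thm:rank} cannot be weakened to $k\geq s(X)$. If $M=\Omega/\G$ is closed and oriented and $\Omega$ is decomposable, then $s(\Omega)=d$ and $\|M\|=0$, so no non-zero class in ${\rm H}^d(\G,\RR)\cong\RR$ is bounded.
\end{rem}

\end{document}
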